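\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sn}{\mathfrak S}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\td}{\operatorname{td}}

\title{Hyper-K\"ahler Manifolds Fibered by Non-Simple Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kamenova classified projective hyper-K\"ahler fourfolds fibered by products of elliptic curves, assuming a section and two genericity conditions. We classify all Lagrangian fibrations of compact hyper-K\"ahler manifolds over $\PP^n$ whose very general fiber is not simple, or has any endomorphism besides the integers. There are three families: Hilbert schemes of elliptic K3 surfaces, generalized Kummer varieties of elliptic tori, and one further family in dimension four.
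\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Examples of compact hyper-K\"ahler manifolds are scarce, and the standard ones are the two series of Beauville \cite{Bea}. One way to approach the general case is through fibrations. By Matsushita \cite{Mat} and Hwang \cite{Hw}, a fibration of a $2n$-dimensional hyper-K\"ahler manifold over a smooth base is Lagrangian, its smooth fibers are abelian varieties, and its base is $\PP^n$. One may then prescribe the shape of the fibers and ask for the total space. In dimension four, Markushevich \cite{Mar} treated Jacobians of genus two curves, and Kamenova treated products of elliptic curves.

\begin{thm}[Kamenova, \cite{Kam}]\label{kam}
Let $\bar V\to\PP^2$ be a normal double cover with involution $i$ and branch curve $D$. Let $\mathcal E\dashrightarrow\bar V$ be an elliptic fibration with a section and with discriminant $\Sigma$. Suppose that $(\mathcal E\times_{\bar V}i^*\mathcal E)/i$ is resolved by a projective hyper-K\"ahler fourfold $X$, fibered over $\PP^2$ with a section. Suppose also that
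\begin{enumerate}
\item[\rm(1)] the general fiber of $\mathcal E$ over $\Sigma$ is irreducible and semistable;
\item[\rm(2)] the image of $\Sigma$ avoids the singular points of $D$, and $\Sigma\cap i(\Sigma)$ is finite.
\end{enumerate}
Then $\bar V\cong\PP^1\times\PP^1$, and $X$ is birational to $\Hilb^2(S)$ for an elliptic K3 surface $S$ with a section.
\end{thm}

Two later works are closely related. Kim, Laza and Martin \cite{KLM} showed that the fiber of an isotrivial fibration is isogenous to a power of an elliptic curve. They classified the isotrivial fibrations which have a rational section and whose monodromy cover is an abelian variety, and left the others open. Varvak \cite{Var} showed that in the non-isotrivial case the very general fiber is isogenous to a product of $k$ Hodge-generic abelian varieties of the same dimension. He expects that $k=1$ or $k=n$ when the total space is smooth.

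We give the complete classification. It holds in every dimension, allows isogenies, and assumes no section, no projectivity and no genericity.

\begin{thm}\label{main}
Let $X$ be a compact hyper-K\"ahler manifold of dimension $2n\ge4$, and let $f:X\to\PP^n$ be an Abelian fibration. Assume that the endomorphism ring of the very general fiber is not $\ZZ$. Then $f$ is bimeromorphic to a fibration in exactly one of the following families:
\begin{enumerate}
\item[\rm(a)] $\Hilb^n(S)\to\PP^n$, for an elliptic K3 surface $S\to\PP^1$;
\item[\rm(b)] the generalized Kummer variety $K_n(T)\to\PP^n$, for a two-dimensional complex torus $T$ fibered over an elliptic curve;
\item[\rm(c)] $n=2$, and the symplectic resolution of $S^2/(H\times\Sn_2)\to\PP^2$, where $S\to\PP^1$ is a non-isotrivial elliptic K3 surface and $H\cong(\ZZ/2)^4$ acts symplectically on $S$, preserving the fibration.
\end{enumerate}
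All three families occur.
\end{thm}

The hypothesis holds whenever the very general fiber is not simple, and in particular for every isotrivial fibration. Elliptic surfaces are not required to have a section. The fibers in (c) are $(2,2)$-isogenous to elliptic products without being products. Thus Theorem \ref{kam} cannot be extended to isogenies without enlarging its conclusion.

\begin{cor}\label{cor}
\begin{enumerate}
\item[\rm(1)] Theorem \ref{kam} holds without conditions {\rm(1)} and {\rm(2)}.
\item[\rm(2)] Every isotrivial Abelian fibration with $n\ge2$ is bimeromorphic to one of type {\rm(a)} or {\rm(b)}. In particular, manifolds of O'Grady's two deformation types carry none.
\item[\rm(3)] Outside {\rm(a)--(c)}, the very general fiber has Mumford--Tate group $\mathrm{GSp}_{2n}$.
\end{enumerate}
\end{cor}

Part (2) answers a question in \cite{KLM}, and part (3) confirms the expectation of \cite{Var}. In most cases we split the symplectic form on a finite cover, and find that $X$ is birational to a quotient of a torus or of a power of a K3 surface. The form need not split if $f$ is isotrivial with one of six exceptional reflection groups as monodromy. We exclude these by computing Chern numbers from the singularities of the discriminant.

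\section{Preliminaries}

\begin{defn}
A compact K\"ahler manifold $X$ is \emph{hyper-K\"ahler} if it is simply connected and $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. If $\dim X=2n$, an \emph{Abelian fibration} is a surjection $f:X\to\PP^n$ with connected fibers. Two fibrations are \emph{bimeromorphic} if their total spaces are bimeromorphic over an automorphism of $\PP^n$.
\end{defn}

Any normal base is $\PP^n$ when $n=2$ \cite{HX}, and a proof for all $n$ has recently appeared \cite{OAI}; we do not use this. We write $F$ for a smooth fiber, $L$ for the pull-back of the hyperplane class, $q$ for the Beauville--Bogomolov form, and $e$ for the Euler number.

\begin{thm}\label{basic}
Let $f$ be an Abelian fibration.
\begin{enumerate}
\item[\rm(1)] {\rm(Matsushita, \cite{Mat})} Every component of every fiber is Lagrangian.
\item[\rm(2)] {\rm(Bakker, \cite{Bak})} The period map is constant or generically immersive.
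\item[\rm(3)] {\rm(Kim--Oguiso--Shinder, \cite{KOS}; Kamenova--Verbitsky, \cite{KV})} For a prime divisor $D\subset\PP^n$, the multiplicities of the components of $f^*D$ have no common factor.
\end{enumerate}
\end{thm}

Part (3) is needed only in Case 3 of the proof. We next describe the three families.

\begin{exa}\label{examples}
In (a) the base is $\mathrm{Sym}^n\PP^1$, and the monodromy-invariant polarization of the fiber is principal. In (b), for a fibration $T\to C$, the base is the fiber of the sum map $\mathrm{Sym}^{n+1}C\to C$. The fibration is isotrivial, with invariant polarization of type $(1,\dots,1,n+1)$.

The fourfolds in (c) are an instance of Fujiki's construction \cite{Fuj,Men}. The group $H$ acts diagonally on $S^2$. Stabilizers in $H$ are cyclic, so the eight fixed points of each involution form one orbit. Hence the singularities of $S^2/(H\times\Sn_2)$ are locally $A_1\times\CC^2$ or $A_1\times A_1$, and blowing up the singular surfaces resolves them symplectically. The resolution has $h^{2,0}=1$. It is simply connected because the group is generated by elements with fixed points.

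The kernel and image of $H\to\mathrm{Aut}(\PP^1)$ have rank at most two, so both are $(\ZZ/2)^2$. The base is therefore $\mathrm{Sym}^2\PP^1/(\ZZ/2)^2\cong\PP^2$. The very general fiber is $(E\times E')/(\ZZ/2)^2$ with $E,E'$ non-isogenous. Its only elliptic subgroups are $E$ and $E'$, which meet in four points, so it is not a product. Thus the three families are disjoint.

For an example, resolve the surface $y^2=x(x-a)(x-b)$ in $\PP(1,1,4,6)$, where $a,b$ are general in the span of $s^4+t^4$ and $s^2t^2$. The group $H$ is generated by the $2$-torsion translations and the substitutions $(s,t)\mapsto(is,-it)$ and $(s,t)\mapsto(t,-s)$.
\end{exa}

A \emph{symplectic reflection} is a symplectic automorphism of finite order with a fixed component of codimension two. We use the Shephard--Todd names for complex reflection groups \cite{LT}. An irreducible one, of rank $n\geq2$ and with rational or imaginary quadratic character field, is either $\Sn_{n+1}$, a monomial group $G(m,p,n)$, or a primitive group. The primitive ones containing reflections of order greater than two are
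\begin{equation}\label{six}
G_4,\ G_5,\ G_8\ \ (n=2),\qquad G_{25},\ G_{26}\ \ (n=3),\qquad G_{32}\ \ (n=4).
\end{equation}
Those not generated by $n$ reflections are $G(m,p,n)$ with $1<p<m$, $G_{12}$ and $G_{31}$.

\begin{thm}\label{res}
Let $Z$ be a symplectic variety with quotient singularities, birational to a smooth symplectic variety $X$. Assume that both are projective, or that they are fourfolds which are projective and birational over $\CC^2$. Then $Z$ has a projective crepant resolution. Consequently:
\begin{enumerate}
\item[\rm(1)] {\rm(Verbitsky, \cite{Ver})} every local group of $Z$ is generated by symplectic reflections;
\item[\rm(2)] {\rm(Bellamy, \cite{Bel})} if a local group is an irreducible reflection group $G\subset\mathrm{GL}(V)$ acting on $V\oplus V^*$, then $G$ is $\Sn_{n+1}$, $G(m,1,n)$ or $G_4$.
\end{enumerate}
\end{thm}

Indeed, a $\QQ$-factorial terminalization of $Z$ is connected to $X$ by flops \cite{Kaw}, and these preserve smoothness by \cite{Nam} and \cite{WW} in the two cases. A crepant resolution of a germ extends to the linear quotient, because the Euler vector field lifts to it.

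\begin{thm}[Nikulin, Mukai, \cite{Nik,Muk}]\label{mukai}
Let a finite group $H$ act faithfully and symplectically on a K3 surface. Each $h\ne1$ has order at most $8$. It has eight fixed points if it is an involution, fewer otherwise, and $24/(p+1)$ if it has prime order $p$. The group $H$ lies in one of eleven groups, of orders $48,72,120,168,192,288,360,384$ or $960$. For the group of order $288$ the invariant part of $H^2$ has rank $3$.
\end{thm}

\begin{thm}[Hitchin--Sawon, Nieper-Wi\ss kirchen, \cite{HS,NW}]\label{nw}
There is a multiple $\ell$ of $q$ such that $\int\td^{1/2}\exp\alpha=(1+\ell(\alpha))^n\int\td^{1/2}$ for all $\alpha\in H^2(X,\CC)$. If $n$ is odd, then $\int\td\exp\alpha=0$ when $\ell(\alpha)=-2$.
\end{thm}

The last assertion is the symmetry of the Riemann--Roch polynomial; see \cite[Proposition 2.1]{DJ}. We record three consequences, in the spirit of Sawon \cite{Saw}. Choose $\Theta\in H^2(X,\QQ)$ with $q(\Theta)=0$ and $\Theta|_F$ ample. Define $\chi$ and $\lambda$ by
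\[
\int L^n\Theta^n=n!\,\chi,\qquad \int c_2L^{n-1}\Theta^{n-1}=12(n-1)!\,\chi\lambda .
\]
Then $\int\td^{1/2}\exp(\Theta+tL)=\chi(t+\lambda/2)^n/n!$, and $\ell(\Theta+tL)=2t/\lambda$.

For $n=2$ one has $\int\td^{1/2}=7/8-c_4/3456$ and $c_4=48+12b_2-3b_3$. Guan \cite{Gua} proved that $b_2=23$ or $b_2\le8$. It follows that
\begin{equation}\label{two}
\chi\lambda^2\ge\tfrac{25}4,
\end{equation}
and, taking $\alpha=\sigma+\bar\sigma$, that
\begin{equation}\label{hs}
\Big(\int c_2\sigma\bar\sigma\Big)^2=2(248-b_2)\int(\sigma\bar\sigma)^2\qquad\text{if }b_3=0.
\end{equation}
For $n=3$ put $\gamma=\int c_4L\Theta$ and $\gamma'=\int c_2^2L\Theta$. Then $7\gamma'-4\gamma=720\chi\lambda^2$, and $-\lambda$ is a root of $\chi t^3/6+\chi\lambda t^2/2+(3\gamma'-\gamma)t/720+4$. Hence
\begin{equation}\label{three}
4=\tfrac2{21}\chi\lambda^3+\tfrac1{1008}\lambda\gamma .
\end{equation}

\section{Proof of the Main Theorem}

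We assume that $X$ is projective until \S\ref{end}.

\subsection{Local monodromy}

Fix K\"ahler metrics on $X$ and $\PP^n$. A tangent vector $v$ at a regular value of $f$ defines a holomorphic $1$-form $\iota_v\sigma$ on the fiber. The form $\sigma$ is nondegenerate, $df$ is bounded, and the fibers are Lagrangian of constant volume. So there is $c>0$ with
\begin{equation}\label{norm}
\|\iota_v\sigma\|_{L^2}\ge c\,|v|.
\end{equation}
The next lemma is essentially known; compare \cite{HO} and \cite[\S3]{Var}. We include a proof of the form we need.

\begin{lem}\label{mono}
Let $M$ be the local monodromy on $H^1(F)$ around a prime divisor $D$. Then $M-1$ has rank at most two. If $M$ has order two, then $f^*D$ has a component of multiplicity two.
\end{lem}

\begin{proof}
Take coordinates $(x,y)\in\CC\times\CC^{n-1}$ at a general point $b$ of $D=\{x=0\}$. By Theorem \ref{basic}(1), the class of $\sigma$ in $H^2(X_b)$ lies in $F^2\cap W_1=0$. So $\sigma=d\eta$ near $X_b$. The classes of $\eta$ on the smooth fibers form a multivalued holomorphic function $a$ with values in $H^1(F,\CC)$, and $\partial_va=[\iota_v\sigma]$. The Hodge norm of $a$ is bounded, so Schmid's norm estimates give $a=O(|\log|x||^{1/2})$ on sectors. Therefore
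\[
a=\sum_{0\le\alpha<1}x^\alpha\exp\Big(\frac{N\log x}{2\pi i}\Big)a_\alpha(x,y),
\]
where $N$ is the logarithm of the unipotent part of $M$, the $a_\alpha$ are holomorphic, and $Na_0(0,y)=0$. As $x\to0$, the vectors $\partial a/\partial y_j$ converge in $\ker(M-1)$. The Hodge norm on $H^{1,0}$ is the restriction of a flat Hermitian form. By \eqref{norm}, the limits span an $(n-1)$-dimensional space on which this form is positive definite. It is negative definite on the conjugate space, so $\dim\ker(M-1)\ge2n-2$.

Suppose that $M$ has order two, so that $a=a_0+x^{1/2}a_{1/2}$. If $a_{1/2}(0,y)$ vanished identically, the same argument applied to all $n$ derivatives would give $M=1$. Hence $a$ is an immersion in $(x^{1/2},y)$ at a general point of $D$.

After a base change $x=t^m$, the fibration becomes bimeromorphic to a smooth family $\mathcal A$ of abelian varieties with an action of $\mu_m$. Dividing by the subgroup acting trivially over $t=0$, we may assume that the action there is faithful. Then $m$ is even, and $\sigma^n$ vanishes to order $m/2-1$ along $t=0$. A nontrivial element with a fixed point is not a translation, but its square is. It is thus an involution with fixed locus of codimension two, and $\mathcal A/\mu_m$ has canonical singularities. If $m>2$, then $\sigma^n$ vanishes along every divisor over $D$ in every model, which is false on $X$. So $m=2$. The central fiber of $\mathcal A/\mu_2$ is then a divisor of multiplicity two along which $\sigma^n$ does not vanish. Such a divisor is not exceptional over the smooth variety $X$.
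\end{proof}

\subsection{Splitting the symplectic form}\label{split}

Suppose for the moment that $f$ is isotrivial, and compare \cite[\S2]{KLM}. Trivializing the polarized fibers gives a normal Galois cover $\pi:U\to\PP^n$. Its group $\Gamma$ acts faithfully on $F$ by affine maps, and $X=(U\times F)/\Gamma$ over the regular values. Since $h^{2,0}(X)=1$, the K\"unneth formula gives
\[
\sigma=\sum_i dw_i\wedge dz_i .
\]
Here the $z_i$ are linear coordinates on $F$, and the $dw_i$ are holomorphic on a resolution of $U$. We view $w$ as a multivalued map to $V=(T_0F)^*$. The linear part $G\subset\mathrm{GL}(V)$ of $\Gamma$ is irreducible, since otherwise $\sigma$ would split into two invariant forms. It is generated by meridians of the discriminant, which act as reflections by Lemma \ref{mono}. Its character field is rational or imaginary quadratic, because $V\oplus\bar V\cong H^1(F,\CC)$. We call $f$ \emph{exceptional} if it is isotrivial and $G$ is in the list \eqref{six}.

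\begin{prop}\label{quot}
If $f$ is as in Theorem \ref{main} and is not exceptional, then $X$ is birational to $W/\Gamma$. Here $W$ is an abelian variety or the $n$-th power of a K3 surface, $\Gamma$ is a finite group of symplectic automorphisms, and $W\to\PP^n$ is a morphism.
\end{prop}

\begin{proof}
We first find a Galois cover $B'\to\PP^n$ with two properties:
\begin{enumerate}
\item[(i)] along each branch divisor, the inertia group and the local monodromy $M$ have order two;
\item[(ii)] on a smooth model of $X\times_{\PP^n}B'$, the form $\sigma$ is a sum of $n$ holomorphic forms $\sigma_i$ of rank two.
\end{enumerate}
If $f$ is isotrivial and all reflections in $G$ have order two, take the cover with group $G$ and put $\sigma_i=dw_i\wedge dz_i$. If $G$ is monomial, take the cover defined by $G\to\Sn_n$, with the same forms in monomial coordinates.

Now let $f$ be non-isotrivial. Identify the tangent space of the base with $H^{1,0}(F)$. The derivative of the period map becomes a symmetric cubic form $C$ \cite{DM}, which has no kernel by Theorem \ref{basic}(2). An endomorphism $\phi$ of the very general fiber is locally flat, so $C(u,\phi v,v')=C(u,v,\phi^\dagger v')$, where $\dagger$ is the Rosati involution. By symmetry,
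\[
C(u,v,\phi^\dagger v')=C(\phi u,v,v')=C(u,\phi^\dagger v,v')=C(u,v,\phi v').
\]
Thus $\phi=\phi^\dagger$ for all $\phi$, and $\mathrm{End}(F)\otimes\RR=\RR^k$ with $k\ge2$. Let $B'$ be the cover defined by the monodromy action on the primitive idempotents $\epsilon_1,\dots,\epsilon_k$.

Over the regular values, a multisection gives a fiberwise isogeny from $X$ to an abelian scheme $A$, and $\sigma$ descends to $A$. The zero section is Lagrangian, since $\PP^n$ has no holomorphic $2$-forms. So, up to a constant, $\sigma=\langle da\wedge d\theta\rangle$, where $a$ is as in Lemma \ref{mono} and $\theta\in H_1(F,\RR/\ZZ)$ is the flat fiber coordinate. The pull-back $\phi^*\sigma=\langle da\wedge\phi\,d\theta\rangle$ is holomorphic on a smooth projective model of $A\times_{\PP^n}B'$, and it is linear in $\phi$. We therefore get holomorphic forms $\sigma_i=\epsilon_i^*\sigma$, of rank $\dim\epsilon_iH_1(F,\RR)$, with sum $\sigma$.

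The sum of the $\sigma_i$ over a monodromy orbit descends to $X$, so the monodromy is transitive on the $\epsilon_i$. Hence some meridian moves an idempotent. As $M-1$ has rank at most two, the spaces $\epsilon_iH_1(F,\RR)$ have dimension two. For the same reason, any such meridian exchanges exactly two of them and has order two. This proves (i) and (ii).

Let $P\subset X$ be the union of the components of odd multiplicity over the branch divisors of $B'$. By Lemma \ref{mono}, $P$ omits a component over each of them, so it is very exceptional over $\PP^n$. By \cite[Theorem 1.8]{Bir}, a minimal model program for $(X,\varepsilon P)$ over $\PP^n$ contracts $P$. The result $\bar X$ has canonical singularities and trivial canonical class. By Abhyankar's lemma, the normalization of $\bar X\times_{\PP^n}B'$ is quasi-\'etale over $\bar X$.

By the decomposition theorem \cite[Theorem 1.5]{HP}, a further quasi-\'etale cover is a product of an abelian variety and of singular Calabi--Yau and irreducible symplectic varieties. Each $\sigma_i$ is a sum of forms on the factors. On a non-abelian factor some $\sigma_i$ is nonzero, and hence symplectic. So every such factor is a K3 surface with du Val singularities and no quasi-\'etale cover by a torus. Its smooth locus has finite fundamental group \cite{Cam}, which we may assume trivial. After an isogeny of the abelian factor, the cover is Galois. Its group preserves the abelian factor and permutes the others. Since $h^{2,0}(X)=1$, there is only one orbit of factors. It remains to resolve the K3 factors minimally.
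\end{proof}

Since $W/\Gamma$ is simply connected, $\Gamma$ is generated by stabilizers of points. By Theorem \ref{res}(1), it is generated by symplectic reflections.

\subsection{Case 1: $W=S^n$}

The pull-back of $L$ is a sum of semiample classes from the factors. These are permuted by $\Gamma$, and $L$ has numerical dimension $n$, so each defines an elliptic fibration. Thus $W\to\PP^n$ factors through $(\PP^1)^n$, and $(\PP^1)^n/\Gamma=\PP^n$.

The elements of $\Gamma$ acting on a single factor generate a normal subgroup $N^n$. Replacing $S$ by the minimal resolution of $S/N$, we may assume $N=1$. Every reflection then has the form $(x_i,x_j)\mapsto(g^{-1}x_j,gx_i)$. Using $n-1$ reflections to identify the factors, we get $\Gamma=\Gamma_0\rtimes\Sn_n$. Let $I$ be the set of $g$ with $(g,g^{-1},1,\dots,1)\in\Gamma$, and let $H$ be the group it generates.

For $n=2$ we have $\Gamma_0=\{(h,\vartheta h)\}$ for an involution $\vartheta$ of $H$. For $n\ge3$, the commutator of $(g,g^{-1},1,\dots)$ and $(h,1,h^{-1},\dots)$ acts on a single factor. So $H$ is abelian, as in \cite{Men}, and $\Gamma_0=\{\prod h_i=1\}$; we put $\vartheta h=h^{-1}$. If $H=1$ we are in (a). Assume that $H\neq1$.

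Take $h\ne1$, $x\in S^h$ and $y\in S^{\vartheta h}$, and complete $(x,y)$ by general points of $S$. The resulting point has a nontrivial stabilizer, so it is fixed by a reflection, and $y\in Hx$. Therefore $S^h$ lies in one $H$-orbit.

Let $h$ have prime order $p$. Subgroups of order $p$ in a finite subgroup of $\mathrm{SL}_2$ are conjugate, so the normalizer of $\langle h\rangle$ is transitive on $S^h$. Thus $24p/(p+1)$ divides $|H|$. For $p=2,3,5,7$ this number is $16,18,20,21$. We conclude that
\begin{equation}\label{div}
16\text{ divides }|H|,\qquad\text{and}\qquad144\text{ divides }|H|\text{ if }3\text{ does}.
\end{equation}

\medskip\noindent{\bf Case 1.1: $n\ge3$.}
By \eqref{div} and Theorem \ref{mukai}, $H$ contains a Klein group $\{1,g,h,gh\}$. Choose points $x,y,z$ fixed by $g,h,gh$ respectively. They lie in distinct orbits, because their stabilizers are cyclic and $H$ is abelian. Completing $(x,y,z)$ by general points gives a point fixed by $(g,h,gh,1,\dots)$ and by no reflection. This contradicts Theorem \ref{res}(1).

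\medskip\noindent{\bf Case 1.2: $n=2$.}
Let $\rho$ be the rank of $H^2(S)^H$, and let $c$ be the number of conjugacy classes of reflections in $\Gamma$. Each reflection fixes a copy of $S$, and the other nontrivial elements have isolated fixed points. By the McKay correspondence \cite{Bat}, $b_3(X)=0$ and $b_2(X)=\rho+c$. The forms $\sigma_S,\bar\sigma_S$, the fiber class and an ample class give $\rho\ge4$. The Lefschetz formula gives
\begin{equation}\label{lef}
\rho+2=\frac1{|H|}\Big(24+\sum_{h\ne1}|S^h|\Big)\le8+\frac{16}{|H|}.
\end{equation}

We claim that $c\le16$; the first step resembles the degree count in \cite{Kam}. Let $K$ be the kernel of the action of $\Gamma$ on $\PP^1\times\PP^1$. The conjugacy classes of involutions in $\Gamma/K$ that exchange the factors correspond to the components of the branch curve of $(\PP^1\times\PP^1)/\Gamma_0\to\PP^2$. This curve has even degree. The degree is less than six, since $-K_{\PP^1\times\PP^1}$ is ample. So there are at most four such classes. The group $K$ acts faithfully by translations on the fibers of $S$, so it is abelian on at most two generators. The reflections above one involution thus form at most $|H^1(\ZZ/2,K)|\le4$ classes, which proves the claim.

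On a crepant resolution, $c_2$ is the orbifold Chern class plus $\frac32$ times the $A_1$-surfaces, when paired with classes from the quotient. There are $|I|$ reflections, and $\sigma$ restricts to $2\sigma_S$ on their fixed surfaces. With $v=\int_S\sigma_S\bar\sigma_S$ we obtain
\[
\int(\sigma\bar\sigma)^2=\frac{2v^2}{|H|},\qquad\int c_2\sigma\bar\sigma=\frac{(24+6|I|)v}{|H|}.
\]
By \eqref{hs},
\begin{equation}\label{dio}
9(4+|I|)^2=(248-b_2)\,|H|.
\end{equation}
If $5\le b_2\le8$, then \eqref{dio} forces $3$ to divide $|H|$. By \eqref{div} and Theorem \ref{mukai}, $|H|$ is $144$ or $288$. The first is impossible because $248-b_2$ is not a square, and the second because $\rho\ge4$.

So $b_2=23$ and $\rho\ge7$. Now \eqref{div} and \eqref{lef} show that $|H|=16$ and that every $h\ne1$ is an involution. Equation \eqref{dio} gives $I=H$, so $\vartheta$ is the identity. This is (c), unless $S$ is isotrivial.

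Suppose that $S$ is isotrivial. Its monodromy fixes the $2$-torsion of the fiber, so it is $\pm1$. Hence there are four fibers of type $I_0^*$, and $S$ is the Kummer surface of an abelian surface $T$ fibered over an elliptic curve. Elements of $H$ lift to $T$. They act on the fiber with linear part $\pm1$ and are symplectic, so $H=T[2]$. The isogeny $(x,y)\mapsto(x+y,x-y)$ of $T^2$ has as kernel the diagonal $T[2]$. It normalizes the group of signed permutations and respects the fibration. It therefore identifies $f$ birationally with $\Hilb^2(S)\to\PP^2$, which is (a).

\subsection{Case 2: $W$ is an abelian variety}

We may assume that $\Gamma$ contains no translations. The map to $\PP^n$ factors through a quotient of $W$ by an invariant Lagrangian subtorus. So $T_0W=V\oplus V^*$, and $\Gamma$ maps isomorphically onto a reflection group $G\subset\mathrm{GL}(V)$. As before, $G$ is irreducible, with rational or imaginary quadratic character field.

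Every reflection of $G$ has a fixed point in $W$. Indeed, let $G_H$ be the cyclic group fixing a reflecting hyperplane $H$, with generator $r$. It acts on $W/(r-1)W$ by translations, so its elements with fixed points form a subgroup. Reflections with fixed points generate $G$. There is a character of $G$ which is faithful on $G_H$ and trivial on reflections in non-conjugate hyperplanes \cite{LT}. So this subgroup is all of $G_H$. It follows that any $n$ reflections with independent roots have a common fixed point.

Suppose that $G\cong G(m,p,n)$ with $p<m$. The diagonal reflections $r_i$ define abelian surfaces $W_i=(r_i-1)W$, and $\Gamma$ lifts along the isogeny $\prod W_i\to W$. A lift of $r_i$ with a fixed point acts only on $W_i$, and is not a translation. The quotient by all elements acting on a single factor is therefore a power of a singular K3 surface, and we are in Case 1.

The group $G_{12}$ contains $G(6,6,2)$, and $G_{31}$ contains $G_{29}$. These subgroups are irreducible and generated by $n$ reflections, so they fix a point. Its stabilizer has only reflections of order two, and by Theorem \ref{res}(2) it is $\Sn_{n+1}$ or $G(2,1,n)$. Neither is large enough.

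In all other cases $G$ fixes a point, which we take as origin, and Theorem \ref{res}(2) leaves $G_4$ and $\Sn_{n+1}$. A reflection subgroup of $G_4$ containing $-1$ is the whole group. So all $256$ fixed points of $-1$ would be fixed by $G_4$, whereas an element of order four has only $16$. Thus $G=\Sn_{n+1}$.

Write $H_1(W,\QQ)=A_n\otimes Q$, where $A_n$ is the root lattice. Let $\Lambda\subset Q$ be the lattice of those $x$ for which $\alpha\otimes x$ is integral, for a root $\alpha$. Applying the reflections gives
\[
A_n\otimes\Lambda\subset H_1(W,\ZZ)\subset A_n^*\otimes\Lambda,\qquad W^G=(A_n^*\otimes\Lambda)/H_1(W,\ZZ).
\]
An $(n+1)$-cycle has $(n+1)^4$ fixed points and lies in no proper reflection subgroup. So $|W^G|=(n+1)^4$, and $H_1(W,\ZZ)=A_n\otimes\Lambda$. Hence $W=A_n\otimes T$ for an abelian surface $T$. The invariant Lagrangian subtorus is $A_n\otimes E$ for an elliptic curve $E\subset T$. This is (b).

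\subsection{Case 3: $f$ is exceptional}

We show that this case does not occur, using the notation of \S\ref{split}. The map $w$ defines a flat conical structure on $\PP^n$, of the kind studied in \cite{CHL,Pan}.

\medskip\noindent{\bf Local structure.}
Fix $b\in\PP^n$ and $u\in\pi^{-1}(b)$, and normalize $w(u)=0$. The stabilizer $\Gamma_b$ of $u$ is generated by meridians. Let $G_b$ be its linear part, write $V=V_b\oplus V^{G_b}$, and call $r=\dim V_b$ the \emph{rank} of $b$. Let $F_b,F_b'\subset F$ be the abelian subvarieties corresponding to the two summands. They are orthogonal for $\Theta$.

Suppose a meridian of $D=\{x=0\}$ acts on $F/F_b$ by a translation of order $k$. Then adjoining $x^{1/k}$ gives an \'etale cover of $X$ locally over $D$, so $k$ divides $f^*D$. By Theorem \ref{basic}(3), $k=1$. Thus $\Gamma_b$ acts trivially on $F/F_b$. The $G_b$-invariant combinations of the $dw_i$ and $dz_i$ are holomorphic on $X$ near $X_b$, and so are the dual vector fields. Their flows identify a neighborhood of $X_b$ with
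\begin{equation}\label{prod}
(\CC^{n-r},0)\times(Y_b\times F_b')/(F_b\cap F_b').
\end{equation}
Here $Y_b\to(\CC^r,0)$ is smooth and symplectic. It is bimeromorphic to $(U_b\times F_b)/\Gamma_b$ for a slice $U_b$ of $U$.

By \eqref{norm}, the continuous function $|w|^2-c'|x|^2$ is plurisubharmonic near $b$, for local coordinates $x$ and some $c'>0$. So $w$ is constant on no curve, and is finite at $u$. In particular, the points of rank $r$ form a locus of codimension $r$.

The Euler field $\xi=\sum w_i\partial/\partial w_i$ on the slice is dual to $\sum w_i\,dz_i$, so it is holomorphic on $Y_b$. Since $w$ is finite, the flow of $i\xi$ is periodic and that of $-\xi$ contracts the base. So $\CC^r$ has coordinates of positive rational weights $\Delta_j$, where $w$ has weight one. Moreover $Y_b$ extends to a variety with a $\CC^*$-action, projective over $\CC^r$. To see this, average a relatively ample line bundle over the circle and take $\mathrm{Proj}$ of its homogeneous sections.

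If $r=1$, then $w=x^\beta$, where $0<\beta<1$ by \eqref{norm}. Kodaira's classification gives $e(Y_b)=12(1-\beta)$. The form $dw_1\wedge\dots\wedge dw_n$ has a pole of order $1-\beta_D$ along each component $D$ of the discriminant. Hence
\begin{equation}\label{c1}
\sum_D(1-\beta_D)\deg D=n+1.
\end{equation}

\begin{lem}\label{chern}
Let $\Pi\subset\PP^n$ be a general linear subspace of dimension $r\in\{1,2\}$. Put $\chi_b=(\Theta^r\cdot F_b)/r!$. Summing over the points of rank $r$ in $\Pi$, we have
\[
\int c_{2r}(X)L^{n-r}\Theta^{n-r}=(n-r)!\,\chi\sum_b\frac{e(Y_b)}{\chi_b}.
\]
\end{lem}

\begin{proof}
Call a connection on $T_X$ adapted to a local torus action if it is invariant, and its covariant derivative along the generating fields is the Lie derivative. This condition is convex, and it makes the Chern forms basic. By \eqref{prod} there is a connection adapted to $F_b'$ near each $X_b$, and $F'_{b'}\supset F'_b$ for $b'$ near $b$.

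A partition of unity now gives a connection over $f^{-1}(\Pi)$ with the following properties. Outside small balls around the points of rank $r$, it is locally adapted to a locally free action of a torus of complex dimension at least $n-r+1$. Over the ball around $b$, it is the sum of a trivial connection and a connection on $T_{Y_b}$ for which $\xi$ is parallel near the boundary. These requirements are compatible because $\xi$ commutes with the tori.

The form $c_{2r}$ vanishes outside the balls, since the local quotients of $f^{-1}(\Pi)$ have real dimension at most $4r-2$. On $Y_b$ it has compact support, and its integral is the index $e(Y_b)$ of the outward field $\xi$. So $b$ contributes $e(Y_b)(\Theta^{n-r}\cdot F_b')/|F_b\cap F_b'|=(n-r)!\,\chi\,e(Y_b)/\chi_b$.
\end{proof}

Writing $\chi_D$ for $\chi_b$ at a general point of $D$, we get
\begin{equation}\label{lam}
\lambda=\sum_D(1-\beta_D)\deg D/\chi_D.
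\end{equation}

\medskip\noindent{\bf Case 3.1: $n=2$.}
Let $\delta$ be the least $\chi_D$. Then $\lambda\le3/\delta$ by \eqref{c1} and \eqref{lam}. In $G_4$, $G_5$ and $G_8$, every root has a conjugate at an angle whose squared cosine is $\frac13$ or $\frac12$. So $F$ contains two elliptic curves of degree $\delta$ at such an angle. Pulling $\Theta$ back to their product gives $\chi\le\frac23\delta^2$. Thus $\chi\lambda^2\le6$, contrary to \eqref{two}.

\medskip\noindent{\bf Points of rank two.}
From now on $G$ is $G_{25}$, $G_{26}$ or $G_{32}$. Its parabolic subgroups of rank two are $G_4$ and $\mu_3\times\mu_3$ for $G_{25}$ and $G_{32}$. For $G_{26}$ they are $G_4$, $G(3,1,2)$ and $\mu_2\times\mu_3$. Let $D_1,D_2,D_3$ be the parts of the discriminant with
\[
\beta_1=\tfrac23,\qquad\beta_2=\tfrac13,\qquad\beta_3=\tfrac12,
\]
and let $d_i$ be their degrees. The Kodaira types are $IV$, $IV^*$ and $I_0^*$, and $D_3$ is nonempty only for $G_{26}$. At a point of rank two, let $\delta_i$ be the weight of the equation of $D_i$ in $\CC^2$. Put
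\[
s_i=\frac{\delta_i(\delta_i-1/\beta_i)}{\Delta_1\Delta_2},\qquad
p=\frac{(\Delta_1-1)(\Delta_2-1)}{\Delta_1\Delta_2},\qquad
\tau=\frac{\big(\sum(1-\beta_i)\delta_i\big)^2-\sum(1-\beta_i)^2\delta_i/\beta_i}{\Delta_1\Delta_2}-2p .
\]

\begin{lem}\label{cones}
A point of rank two has one of the following types. In type $0$, $w=(x_1^\beta,x_2^{\beta'})$.
\[
\begin{array}{c|c|c|c|c|ccc}
\text{type}&G_b&\text{discriminant}&(\Delta_1,\Delta_2)&(\delta_1,\delta_2,\delta_3)&s_1&s_3&\tau\\\hline
0&\text{abelian}&\text{node}&(1/\beta,1/\beta')&&0\text{ or }2&0&0\\
1&G_4&\text{cusp}&(4/3,2)&(4,0,0)&15/4&0&1/6\\
2&G_4&\text{tacnode}&(2,4)&(4,4,0)&5/4&0&1/2\\
3&G(3,1,2)&\text{tacnode}&(3,6)&(0,6,6)&0&4/3&1\\
4&G(3,1,2)&\text{tacnode}&(3/2,3)&(3,0,3)&1&2/3&1/2\\
5&G(3,1,2)&\text{three lines}&(3,3)&(3,0,6)&1/2&8/3&1/2\\
6&\Sn_3&\text{cusp}&(2,3)&(0,0,6)&0&4&1/3
\end{array}
\]
\end{lem}

\begin{proof}
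The finite map $\CC^2\to V_b/G_b$ is unramified off the reflecting lines. If $G_b$ is abelian, this map is toric, and smoothness of the source gives type $0$.

Suppose $G_b\subset G(3,1,2)$ is non-abelian. The double cover of $\CC^2$ defined by the diagonal subgroup maps to the $(w_1^3,w_2^3)$-plane, unramified off the axes. It is therefore a toric surface $\CC^2/\mu_k$, with $w_j^3=y_j^\nu$ and $\nu\in\{1,2,3\}$. Its quotient by the involution is smooth, so it equals $\CC^2/G(k,k,2)$, and $k$ divides $\nu$. The pairs $(\nu,k)=(1,1),(2,1),(2,2),(3,3)$ give types $3$ to $6$, and $(3,1)$ has rank one.

Now let $G_b=G_4$, with invariants $f_4,f_6$ and discriminant $f_4^3=f_6^2$. Write $(\Delta_1,\Delta_2)=\kappa(a_1,a_2)$ with $a_1,a_2$ coprime integers. The function $f_4^3/f_6^2$ has degree $m=12/(\kappa a_1a_2)$ on the line of orbits $\PP(a_1,a_2)$. At an orbit with isotropy of order $a$, its local degree is $3/a$ over $0$, $2/a$ over $\infty$, $3\beta/a$ over $1$, and $1/a$ elsewhere. Here $\beta=1$ if the orbit is not in the discriminant of $f$.

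Let $\varepsilon_3,\varepsilon_2\in\{0,1\}$ count the orbits with $a>1$ over $0$ and $\infty$. Then $m\equiv\varepsilon_j\pmod j$. By Riemann--Hurwitz there are $m/6+2-\varepsilon_2/2-2\varepsilon_3/3$ points over $1$, each of degree at most three. The image of $G_4$ in $\mathrm{PGL}_2$ is not cyclic. So at least three points over $0,\infty,1$ have degree less than $3,2,3$ respectively. This leaves the following partitions of $m$ over $1$:
\[
1,\qquad1+2,\qquad2+2,\qquad2+2+2 .
\]
The third is impossible, as a product of double transpositions in $\Sn_4$ is not a $3$-cycle. The second gives types $1$ and $2$. It remains to exclude the first and the last.

In the first case $U_b=V_b$. Two meridians generate $\Gamma_b$, and their fixed curves in $F_b$ meet, so $\Gamma_b=G_4$ acts linearly. Apply Theorem \ref{res}(1) to $(V_b\times F_b)/G_4$. All $16$ fixed points of $-1$ in $F_b$ must be fixed by $G_4$, but an element of order four has only four.

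In the last case the weights are $(2,2)$ and the discriminant is three lines of type $IV$. We claim that $\Pic(Y_b)$ has rank one. The invariant polarization is unique up to scale. The flow $\exp(\pi i\xi)$ acts on $U_b$ as an element of $\Gamma_b$ with linear part $-1$. Equivariant rational maps $U_b\dashrightarrow\Pic^0(F_b)$ are constant on $\CC^*$-orbits, so they are $2$-torsion.

To finish the claim we show that each of the three lines has irreducible preimage. Let $r$ be its reflection, $E=(r-1)F_b$, and $E'$ the complementary elliptic curve. For another reflection $r'$ in $G_4$, conjugate to $r$, the map $(1-r)(1-r')$ acts on $E$ as the unit $(1-\omega)^2/3$, where $\omega=e^{2\pi i/3}$. This would be impossible if $F_b=E\times E'$. So $E\cap E'$ is the group of $r$-fixed points of $E$. In \eqref{prod} it permutes the three components of the fiber of type $IV$ transitively. The claim follows.

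The flow $\exp(2\pi i\xi)$ is trivial on $Y_b$, so all weights are integers, and $\sigma$ has weight one. Let $N$ be the fixed component with dense attracting set. Its tangent weights are nonnegative and paired by $k\leftrightarrow1-k$, so they are $0,0,1,1$. Thus $N$ is a projective surface, and the attracting set is $T^*N$. Hence $\Pic(N)$ has rank one. A divisor in the complement of $T^*N$ would be torsion, giving a nonconstant unit on $T^*N$. So there is none, and
\[
\bigoplus_kH^0(N,\mathrm{Sym}^kT_N)=\CC[x_1,x_2],\qquad\deg x_1=\deg x_2=2.
\]
The surface $N$ is $\PP^2$, a K3 surface, or has ample canonical class. The first has vector fields, and the others have no sections of $\mathrm{Sym}^2T_N$ \cite{Kob}. This is a contradiction.
\end{proof}

\begin{lem}\label{pluecker}
Summing over the points of rank two in a general plane $\Pi$, we have
\[
d_i^2=\sum s_i,\qquad\binom{n+1}2=\sum p,\qquad n+1=\sum\tau .
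\]
\end{lem}

\begin{proof}
At a smooth point of $D_i$, let $w$ denote the coordinate along a unit root. Then $w^{1/\beta_i}$ is an equation of $D_i$, well defined up to roots of unity. So a power of its differential trivializes a power of the conormal bundle of $D_i\cap\Pi$, away from the points of rank two. At such a point, let $\varphi$ be the homogeneous equation of $D_i$. The function $d\varphi/d(w^{1/\beta_i})$ on $D_i$ has weight $\delta_i-1/\beta_i$. By the weighted B\'ezout theorem, its orders on the branches sum to $s_i$. This gives the first formula.

The fields $\partial/\partial w_j$ are holomorphic sections of $\pi^*T_{\PP^n}$. At a point of rank one, the kernel of $V\to T_{\PP^n}$ is the root line. So $n-1$ general constant combinations of these fields are independent on the normal surface $\pi^{-1}(\Pi)$, except over the points of rank two. There the degeneracy scheme is defined by $\partial_vx_1$ and $\partial_vx_2$, for a general $v\in V_b$. These functions have weights $\Delta_j-1$, so the scheme has length $|\Gamma_b|\,p$. Computing $c_2(\pi^*T_{\PP^n})$ gives the second formula.

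For the third, square \eqref{c1} and subtract twice the second formula. Then substitute the first formula and $d_id_j=\sum\delta_i\delta_j/(\Delta_1\Delta_2)$ for $i\ne j$.
\end{proof}

Let $N_j$ be the number of points of type $j$ in $\Pi$, and put $k=N_1+3N_2$. Lemma \ref{pluecker} gives
\begin{equation}\label{count}
n+1=\tfrac16k+N_3+\tfrac12N_4+\tfrac12N_5+\tfrac13N_6,\qquad
d_3^2=\tfrac43N_3+\tfrac23N_4+\tfrac83N_5+4N_6 .
\end{equation}
Since $d_1^2$ is an integer, it also gives
\begin{equation}\label{cong}
k\equiv2N_5\pmod4 .
\end{equation}

\medskip\noindent{\bf Case 3.2: $G=G_{32}$.}
Only types $0,1,2$ occur. So $k=30$ and $N_5=0$, contrary to \eqref{cong}.

\medskip\noindent{\bf Case 3.3: $G=G_{26}$.}
The twelve roots of order three form four orthogonal frames, and roots in different frames are not orthogonal. The preimage of $D_1\cup D_2$ in $\pi^{-1}(\Pi)$ supports an ample divisor, so it is connected. Hence two components belonging to different frames meet. They meet over a point with $G_b=G_4$, so $k>0$.

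By \eqref{c1}, $d=d_3$ is $2$, $4$ or $6$. From \eqref{count} and \eqref{cong},
\[
k=24-\tfrac92d^2+9N_5+16N_6>0,\qquad2N_5+3N_6\le\tfrac34d^2,\qquad N_5\equiv\tfrac12d^2\pmod4 .
\]
For $d=2$ the last two conditions are incompatible. For $d=6$ they give $N_5=2,6,10$ with $N_6\le7,5,2$ respectively, and then $k<0$. For $d=4$ the solutions are $(N_5,N_6)=(0,4)$ and $(4,1)$.

The only singularities of the quartic $D_3\cap\Pi$ are $N_5$ nodes and $N_6$ ordinary cusps. A quartic with a cusp is irreducible, with at most three singular points, or is a cuspidal cubic and a line, with at most three nodes. So neither solution occurs.

\medskip\noindent{\bf Case 3.4: $G=G_{25}$.}
Only types $0,1,2$ occur, and $k=24$. We compute both terms of \eqref{three}.

All roots are conjugate, so we may scale $\Theta$ to have $\chi_D=3$ for every $D$. Then $\lambda=4/3$. The group $G$ contains the scalar $\omega$, so $\Lambda=H_1(F,\ZZ)$ is a $\ZZ[\omega]$-lattice with a Hermitian form. Let $R$ be spanned by primitive roots $\alpha_1,\alpha_2,\alpha_3\in\Lambda$ of the standard generators. They have norm $3$. Adjacent roots have inner product of absolute value $\sqrt3$, and $\alpha_1\perp\alpha_3$. Thus $R$ has determinant $9$, and $\chi\le9$.

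Invariance under the reflections gives $\Lambda\subset\sqrt{-3}R^*$, so $[\Lambda:R]$ divides $3$. The span of $\alpha_1,\alpha_2$ has determinant $6$, and the same argument shows that its index in its saturation divides $4$. That index also divides $3$, so it is one. Hence $\chi_b=6$ for types $1$ and $2$.

For each of the types $0,1,2$, the group $\Gamma_b$ is generated by two meridians. So it fixes a point of $F_b$ and equals $G_b$.

In type $0$, write $F_b=(E'\times E'')/K$. Then $Y_b$ is birational to $(Y'\times Y'')/K$, where $Y'$ and $Y''$ are elliptic surfaces with a fiber of type $IV$ or $IV^*$. If $K\ne0$, it has order three and acts nontrivially on both factors. It fixes a point of each singular fiber, namely the triple point or a point of the central curve. This contradicts Theorem \ref{res}(1). So $K=0$ and $\chi_b=9$. By birational invariance \cite{Bat}, $e(Y_b)=144(1-\beta)(1-\beta')=144p$.

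In type $1$, the base is the quotient of $\CC^2$ by the reflection group $G_4$. So $Y_b$ is birational to $Z/G_4$, where $Z=\mathrm{Bl}_0\CC^2\times F_b$. The form $\sigma^2$ vanishes to order one over the four reflecting lines, and to order five over the exceptional curve. Batyrev's formula for stringy Euler numbers of quotient pairs \cite{Bat} gives
\[
e(Y_b)=\frac1{|G_4|}\sum_{gh=hg}\int_{Z^{g,h}}\psi\,de .
\]
Here $Z^{g,h}$ is the common fixed locus, and the integral is with respect to the Euler number. The function $\psi$ is the product of the factors $1/(1+\operatorname{ord}\sigma^2)$ over the divisors through a point.

Because of the $\CC^*$-action, only the exceptional curve contributes. Its general point has stabilizer $\ZZ/2$, six points have $\ZZ/4$, and eight have $\ZZ/6$. Four of those eight lie on the reflecting lines. On $F_b$, elements of order $2,4,6$ have $16,4,4$ fixed points, and elements of order three fix elliptic curves. So $\sum_{g,h}e(F_b^{g,h})$ equals $48$, $96$, $144$ for the three stabilizers. Therefore
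\[
e(Y_b)=\frac1{24\cdot6}\Big(-12\cdot48+6\cdot96+4\cdot144+4\cdot\frac{144}2\Big)=6 .
\]

In type $2$, the base is $\CC^2/G_5$ with $G_5=G_4\times\mu_3$, and the scalars $\mu_3$ act trivially on $F_b$. The form $\sigma^2$ again vanishes simply on four reflecting lines, those over $D_1$. The group order is multiplied by $3$ and the number of contributing pairs by $9$. So $e(Y_b)=18$.

The invariant $p$ equals $1/8$ in type $1$ and $3/8$ in type $2$. By Lemma \ref{pluecker}, its sum over the points of type $0$ is $6-k/8=3$. Lemma \ref{chern} now gives
\[
\gamma=\chi\Big(\frac{144\cdot3}9+\frac{6N_1+18N_2}6\Big)=72\chi .
\]
Then \eqref{three} reads $4=\frac{26}{81}\chi$, which contradicts $\chi\le9$. So there are no exceptional fibrations, and Theorem \ref{main} is proved for projective $X$.

\subsection{End of the proof}\label{end}

Let $X$ be K\"ahler. A local holomorphic $1$-form on the base defines a vertical vector field, whose time-one flow is an automorphism. So a class $t\in H^1(\PP^n,\Omega^1)=\CC$ defines a twist $X_t\to\PP^n$ with the same fibers. This is the degenerate twistor deformation, with period $\sigma+tL$ after normalizing $t$ \cite{Ver2,AR}. It is hyper-K\"ahler for small $t$.

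Suppose $t=-q(\alpha,\sigma)/q(\alpha,L)$ for a rational class $\alpha$. Then $\alpha$ and $L$ have type $(1,1)$ on $X_t$, and they span a class of positive square. So $X_t$ is projective \cite{Huy}. Such $t$ are dense, and hence $X$ is a twist of a projective $X'$.

We have shown that $X'$ is birational over $\PP^n$ to $W/\Gamma$, with $W=S^n$ or $W=A_n\otimes T$ as in (a)--(c). Here $W$ is fibered over $B=(\PP^1)^n$ or $B=A_n\otimes C$. The birational map preserves $\sigma$, so it commutes with the flows. Therefore $X$ is bimeromorphic to the quotient of a $\Gamma$-equivariant twist of $W$.

As $\Gamma$ is finite, this twist depends only on a class in $H^1(B,\Omega^1)^\Gamma$. That space is a line, induced from $H^1(\PP^1,\Omega^1)$ or $H^1(C,\Omega^1)$. So the twist of $W$ is obtained by twisting $S$, together with its $H$-action, or by twisting $T$. Thus $X$ belongs to the same family as $X'$. Example \ref{examples} shows that the families exist and are disjoint. This proves Theorem \ref{main}.\hfill$\Box$

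\begin{proof}[Proof of Corollary \ref{cor}]
(1) The general fiber is a product with a monodromy-invariant principal product polarization. By Example \ref{examples}, only (a) is possible. The cover $\bar V$ parametrizes the two factors of this polarized product, so it is $\PP^1\times\PP^1$. A section of $X$ gives a rational map $\PP^1\times\PP^1\dashrightarrow S$ over the first projection. Its restriction to a general ruling is a section of $S$.

(2) After a twist we may assume $X$ projective. The monodromy acts by automorphisms of $F$, irreducibly on its tangent space, so $\mathrm{End}(F)\ne\ZZ$. Theorem \ref{main} applies, and (c) is not isotrivial. Bimeromorphic hyper-K\"ahler manifolds are deformation equivalent \cite{Huy}, which excludes O'Grady's types.

(3) Outside (a)--(c) the fibration is non-isotrivial with simple very general fiber. So $k=1$ in Varvak's theorem \cite{Var} recalled in the introduction.
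\end{proof}

\end{document}
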